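\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsfonts,a4}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\sA}{{\mathcal A}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\renewcommand{\H}{{\mathbb H}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\hO}{\hat{\mathcal O}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
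\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\curv}{curv}

\begin{document}

\title[Flat connections with arbitrary singularities]{Algebraic differential characters of flat connections with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
In degree at least $2$ and with rational coefficients, the algebraic differential characters of a flat connection on a smooth complex variety extend to every smooth compactification. The residues are arbitrary, and the singularities may be irregular.
\end{abstract}
\maketitle

\section{Introduction}

In \cite{E1} and \cite{E2}, Esnault attached to a smooth complex variety $X$ the groups of algebraic differential characters
$$AD^n(X)=\H^n(X,\sK_n\xrightarrow{d\log}\Omega^n_X\to\ldots\to\Omega^{2n-1}_X),$$
where $\sK_n$ is the Zariski sheaf of Milnor $K$-theory. A character has a class in $CH^n(X)$ and a curvature in $H^0(X,\Omega^{2n}_X)$. The characters of curvature $0$ form a subgroup $AD^n_\infty(X)$, which has a regulator map to $H^{2n-1}(X_{\rm an},\C/\Z(n))$. A flat algebraic connection $(E,\nabla)$ on a smooth variety $U$ has Chern classes $c_n(E,\nabla)\in AD^n_\infty(U)$. We ask whether they extend to a smooth (partial) compactification $X\supset U$.

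For $n\ge2$, their images in the de Rham cohomology of the function field are unramified. This is due to Bloch and Esnault for regular singularities \cite[Theorem~6.1.1]{BE}, and to Esnault in general \cite[Theorem~2.4]{E3}. The classes themselves were extended by Esnault \cite[Theorem~1.1]{E4} when $D=X\setminus U$ is a strict normal crossings divisor along which $\nabla$ has logarithmic poles with nilpotent residues. Extensions of the regulators were constructed by Deligne and by Iyer and Simpson \cite{IS1}, \cite{IS2}. The recent preprint \cite{IS2} proves that these are torsion for $X$ projective and $n\ge2$, and treats quasi-unipotent monodromy by means of parabolic bundles. All these constructions on $X$ require regular singularities and rational exponents.

We remove both hypotheses. Fix once and for all a $\Q$-subspace $V\subset\C$ with $\C=\Q\oplus V$.

\begin{thm}\label{thm1}
Let $X\supset U$ be a smooth (partial) compactification of a smooth complex variety, and let $(E,\nabla)$ be any flat algebraic connection on $U$. For $n\ge2$, the classes $c_n(E,\nabla)\in AD^n(U)\otimes\Q$ lift to classes
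$$c_n(E,\nabla)_X\in AD^n_\infty(X)\otimes\Q$$
which depend on no choice other than $V$ and satisfy the Whitney product formula.
\end{thm}

The Whitney formula involves a class $c_1(E,\nabla)_X$. It is defined only up to a closed regular $1$-form, which does not affect products. The theorem is sharp: it fails for $n=1$, and for every $n\ge 2$ unbounded denominators are necessary (Example \ref{ex}).

\begin{cor}
For every flat connection $(E,\nabla)$ on $U$, the class $c_n(E)\in CH^n(U)\otimes\Q$ is the restriction of a homologically trivial class on $X$.
\end{cor}

No denominators are needed if the connection is \emph{elementary}. This means that at each point of $D$ it has a formal decomposition which is unramified and has exponents in $V$ (Definition \ref{def:el}).

\begin{thm}\label{thm2}
Assume that $D=X\setminus U$ is a strict normal crossings divisor and that $(E,\nabla)$ is elementary. Then $c_n(E,\nabla)\in AD^n(U)$ lifts to $AD^n_\infty(X)$ for $n\ge2$. In particular, this holds if $\nabla$ is regular singular along $D$ and the eigenvalues of the local monodromies generate a torsion free subgroup of $\C^\times$.
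\end{thm}

Both theorems rest on the fact that the polar parts of a flat connection, which are defined only formally along the boundary, come from global forms. An elementary connection of rank $r$ is \emph{of type} $\theta=(\theta_1,\ldots,\theta_r)$ if at every point its polar parts are those of the closed algebraic $1$-forms $\theta_j$ on $U$.

\begin{thm}\label{thm3}
Let $(E,\nabla)$ be a flat connection on $U$, and let $\bar X\supset U$ be a proper compactification. There are a smooth projective variety $Y$ and a generically finite surjection $\pi:Y\to\bar X$ such that $Y\setminus\pi^{-1}(U)$ is a strict normal crossings divisor and $\pi^*(E,\nabla)$ is of type $\theta$ for some $\theta$.
\end{thm}

For a connection of type $\theta$ we construct integral classes, contravariant for all morphisms of pairs (Theorem \ref{thm:type}). Type $0$ means logarithmic poles with nilpotent residues, so this contains the statement of \cite[Theorem~1.1]{E4}. We do not compare our classes with those of \cite{E4} and \cite{IS2}, and we do not prove that their regulators are torsion.

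The construction goes as follows. At every scheme point of $X$ we subtract from $\nabla$ its polar part. This yields an adelic connection without poles, in the sense of H\"ubl and Yekutieli \cite{HY}. Its curvature is triangular, like that of the patched connections of Deligne, Iyer and Simpson. Its Chern forms need not vanish, but they equal those obtained in the same way from $\bigoplus_j(\sO,d+\theta_j)$. The quotient of the two total classes therefore lies in $AD_\infty(X)$. Hodge theory shows that for $X$ projective it is independent of $\theta$ in degrees $n\ge2$. The forms $\theta_j$ in Theorem \ref{thm3} are twice the eigenvalues of a Higgs field, furnished by Mochizuki's wild Kobayashi--Hitchin correspondence. The idea of controlling irregular values by such eigenvalues comes from his resolution of turning points \cite{M1}. Finally we take the trace from $Y$ to $X$.

\section{Normal forms}

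Varieties are complex and connected. A \emph{pair} $(X,D)$ is a smooth variety with a strict normal crossings divisor $D=\sum_iD_i$. We put $U=X\setminus D$. A morphism of pairs is a morphism $f:X'\to X$ with $f(U')\subset U$. For a scheme point $x$ we put $I(x)=\{i: x\in D_i\}$. Let $P$ be the space of closed algebraic $1$-forms on $U$.

\begin{defn}\label{def:el}
A flat connection $(E,\nabla)$ of rank $r$ on $U$ is \emph{elementary} if, for each closed point $x\in X$, the module $E\otimes\hO_x(*D)$ has a basis in which $\nabla$ has the matrix
\begin{equation}\label{nf}
\diag(\omega_1,\ldots,\omega_r)+\sum_{i\in I(x)}N_i\,d\log t_i,\qquad
\omega_j=df_j+\sum_{i\in I(x)}\alpha_{ij}\,d\log t_i.
\end{equation}
Here $t_i$ is a local equation of $D_i$, $f_j\in\hO_x(*D)$ and $\alpha_{ij}\in V$. We require $\omega_j=\omega_l$ whenever $\omega_j-\omega_l$ has no pole; the indices with a given $\omega_j$ form a \emph{block}. The $N_i$ are commuting, constant, nilpotent, block diagonal matrices. Such a basis is called \emph{normal}. The connection is \emph{of type} $\theta\in P^r$ if moreover, at each $x$, a normal basis can be numbered so that no $\omega_j-\theta_j$ has a pole.
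\end{defn}

After a constant change of basis within each block, the $N_i$ are upper triangular. By the local theory of regular singularities \cite[II.5]{D1}, a connection which is regular singular along $D$ is elementary if its exponents lie in $\Z+V$. It is of type $0$ exactly when it has a logarithmic extension with nilpotent residues.

\begin{claim}\label{cl:pull}
The pull back of an elementary connection by a morphism of pairs $f$ is elementary. Type $\theta$ pulls back to type $f^*\theta$.
\end{claim}
\begin{proof}
Write $f^*t_i$ as a unit $u_i$ times a monomial. Transform the pull back of a normal basis by $\exp(-\sum_iN_i\log u_i)$. Then multiply the old blocks by units, so that any two $f^*\omega_j$ whose difference has no pole become equal. The new exponents are integral combinations of the old ones, so they lie in $V$.
\end{proof}

The same transformation accounts for a change of the equations $t_i$.

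\begin{claim}\label{cl:endo}
Let $(E,\nabla)$ be elementary.
\begin{itemize}
\item[(i)] There is a unique bundle $\bar E$ on $X$ extending $E$ whose completion at each closed point is spanned by any normal basis.
\item[(ii)] The formal completion of $\bar E$ along $D_i$ has horizontal endomorphisms $S_i$, $N_i$ and $e_{i,\varphi}$, for $\varphi\in P$, with the following matrices in any normal basis at a closed point of $D_i$: $S_i$ is $\diag(\alpha_{ij})_j$, $N_i$ is as in \eqref{nf}, and $e_{i,\varphi}$ projects to the basis vectors for which $\omega_j-\varphi$ has no pole along $D_i$. They commute with horizontal maps of elementary connections.
\item[(iii)] At the generic point $z_i$ of $D_i$, there are a local equation $t$ and an endomorphism $\Phi$ of $E\otimes\hO_{z_i}(*D)$, commuting with $S_i$, such that $\nabla-\nabla(\Phi)-(S_i+N_i)\,d\log t$ has no pole on $\bar E\otimes\hO_{z_i}$.
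\end{itemize}
\end{claim}
\begin{proof}
Choose a chart meeting $D_i$, with \'etale coordinates $t=t_i,u_2,\ldots,u_d$ in which $D$ is a union of coordinate hyperplanes. Put $\partial=t\partial_t$. Then $\hO_{z_i}=\kappa[[t]]$ with $\kappa={\rm Ker}\,\partial$. At a closed point $x\in D_i$ of the chart we have likewise $\hO_x\subset\kappa_x[[t]]$, where $\kappa_x={\rm Frac}\,\hO_{D_i,x}\supset\kappa$.

We use the Levelt--Turrittin theorem \cite{Le}. Over $\kappa'((t^{1/m}))$, for some $m$ and some finite Galois extension $\kappa'/\kappa$, the module $E$ is canonically a direct sum indexed by classes $a\in\kappa'[t^{-1/m}]/\frac1m\Z$. The summand of $a$ has a basis in which $\nabla_\partial=\partial+a+N$, with $N$ nilpotent with entries in $\kappa'$. The $\kappa'$-span of this basis is $\bigcup_k{\rm Ker}(\nabla_\partial-a)^k$. So once the representative $a$ is fixed, the lattice spanned by the basis and the endomorphism $N$ are canonical. They are compatible with horizontal maps and with extensions of $\kappa$.

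Compare this with \eqref{nf} over $\kappa_x((t))$. We see that we may take $m=1$, and that each class which occurs has a unique representative $a\in V+t^{-1}\kappa'[t^{-1}]$. For the $j$-th normal basis vector, $a$ is congruent to $\langle\omega_j,\partial\rangle$ modulo $t\kappa_x[[t]]$. We use these representatives. On the summand of $a$, let $S_i$ be the constant term of $a$, let $N_i=N$, and let $\Phi\in t^{-1}\kappa'[t^{-1}]$ satisfy $\partial\Phi=a-S_i$. Let $e_{i,\varphi}$ be $1$ on this summand if $a\equiv\langle\varphi,\partial\rangle$ modulo $t\kappa'[[t]]$, and $0$ otherwise. These endomorphisms and the lattice are Galois invariant, hence defined over $\kappa$.

By Cartan's formula, a closed form $\beta$ has no pole along $D_i$ if and only if $\langle\beta,\partial\rangle$ is divisible by $t$. So $S_i,N_i,e_{i,\varphi}$ have the stated matrices at $x$, and the lattice is spanned over $\kappa_x[[t]]$ by the normal basis. Comparing two charts at a common closed point of $D_i$ shows that these three endomorphisms and the lattice do not depend on the chart. In the normal basis, $\Phi$ is diagonal and its entries are the parts of the $f_j$ of negative degree in $t$. This gives (iii).

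Let $\bar E$ be the sheaf of meromorphic sections of $E$ which lie in these lattices at all $z_i$. It is coherent and reflexive. Its completion at $x$ is reflexive and agrees in codimension $1$ with the span of a normal basis. So the two are equal, which gives (i). Finally, modulo $t^k$ each of $S_i,N_i,e_{i,\varphi}$ is a rational section of $\mathcal End(\bar E)/t^k$. It becomes regular over $\hO_x$, so it is regular at $x$ by faithful flatness. This gives (ii).
\end{proof}

By the proof of Claim \ref{cl:pull}, the formation of $\bar E$ commutes with morphisms of pairs. For type $0$, $\bar E$ is the logarithmic extension with nilpotent residues.

\begin{claim}\label{cl:sub}
Let $0\to E'\to E\to E''\to0$ be an exact sequence of flat connections with $E$ elementary. Then $E'$ and $E''$ are elementary, and $0\to\bar E'\to\bar E\to\bar E''\to0$ is exact. If $E'$ and $E''$ are of types $\theta'$ and $\theta''$, then $E$ is of type $(\theta',\theta'')$.
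\end{claim}
\begin{proof}
Over $\hO_x(*D)$, the composition factors of $E$ are the rank one connections $d+\omega_j$. As $V\cap\Z=0$, different blocks give non-isomorphic factors. If $E'\ne0$, it contains one of these factors. The embedding of this factor is a horizontal section of $d+\sum N_i\,d\log t_i$ on the corresponding block. Expansion in monomials shows that such a section is constant. We divide by it and argue by induction on the rank. This shows that $E'$ is spanned by part of a normal basis of $E$, and all assertions follow.
\end{proof}

\section{Adelic connections}

An \emph{algebra of forms} on a smooth variety $X$ is a sheaf $\sA$ of commutative differential graded $\C$-algebras, with a decreasing multiplicative filtration $\sA=F^0\supset F^1\supset\ldots$ by subcomplexes such that $F^p\sA^i=0$ for $i<p$, and with a morphism $\Omega_X^\bullet\to\sA$ sending $\Omega^{\ge p}_X$ to $F^p$. It is a \emph{resolution} if all maps $\Omega_X^{\ge p}\to F^p\sA$ are quasi-isomorphisms. We put
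$$AD^n(X,\sA)=\H^n(X,\sK_n\xrightarrow{d\log}F^n\sA^n\to\ldots\to F^n\sA^{2n-1}).$$
The kernel of $\curv:AD^n(X,\sA)\to H^0(X,F^n\sA^{2n})$ is the group $AD^n_\infty(X,\sA)$ defined by the untruncated complex. For a resolution, it equals $AD^n_\infty(X)$. A section $\beta$ of $F^n\sA^{2n-1}$ defines a class $[\beta]$ with Chow class $0$ and curvature $d\beta$.

The group $AD^n(X,\sA)$ is $\H^{2n}$ of the homotopy fiber product of $\sK_n[-n]\to F^n\sA\leftarrow F^n\sA^{\ge2n}$. Thus, as in \cite{E2}, $AD(X,\sA)=\bigoplus_nAD^n(X,\sA)$ is a commutative ring, and
\begin{equation}\label{prod}
[\beta]\cdot y=[\beta\wedge\curv(y)],\qquad x\cdot y=0\ \text{ if $x$ has Chow class $0$ and }\curv(y)=0.
\end{equation}
An \emph{$\sA$-connection} on a bundle is given in local frames by matrices with entries in $F^1\sA^1$, with the usual transformation rule.

\begin{prop}\label{prop:cw}
Bundles with an $\sA$-connection have classes $c_n\in AD^n(X,\sA)$, functorial in $(X,\sA)$. They lift the Chern classes in $CH^n(X)$, their curvatures are the Chern forms, they satisfy the Whitney formula, and $c_1(\sO,d+\eta)=[\eta]$. For flat connections and $\sA=\Omega_X^\bullet(\log D)$, they are Esnault's classes.
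\end{prop}
\begin{proof}
This is a form of the Weil algebra construction of Beilinson and Kazhdan, see \cite{E2}. Let $G$ be $GL_r$ or a parabolic subgroup. Let $W$ be the free commutative differential graded algebra on the entries of a $\mathfrak g$-valued $1$-form $A$, filtered by the word length in $A$ and $dA$. On the simplicial variety $BG$, the algebras $\Omega^\bullet_{G^q}\otimes W$ form an algebra of forms $\sW$, the face maps acting on $A$ by gauge transformation. It is a resolution, as $W$ is acyclic in positive word length.

One has $H^q(BG,\Omega^p)=0$ for $q<p$, and $H^n(BG,\Omega^n)=(S^n\mathfrak g^*)^G$ (\cite{Bo}, \cite{To}). Hence $\H^{2n-1}(BG,F^n\sW)=0$ and $\H^{2n}(BG,F^n\sW)\subset(S^n\mathfrak g^*)^G$. So an element of $AD^n(BG,\sW)$ is the same as a class in $H^n(BG,\sK_n)$ together with a closed global form in $F^n\sW^{2n}$, both having the same image in $(S^n\mathfrak g^*)^G$.

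For $GL_r$, the universal Chern class and the Chern form of $A$ are such a couple. Indeed, this can be checked on the diagonal torus, where it follows from the case $n=r=1$. This defines the universal class. The Whitney formula holds on the parabolic subgroups, since it holds for both members of the couple.

Local frames of a bundle with an $\sA$-connection define a map from a \v Cech nerve to $BG$, and the connection matrices map $\sW$ to $\sA$. We pull back the universal class. Two systems of frames are compared on their disjoint union.

Finally, let $q:Q\to X$ be the flag bundle of a flat logarithmic connection. The splitting $\tau$ of \cite{E1}, \cite{E2} makes $q^*\Omega_X^\bullet(\log D)$ an algebra of forms on $Q$, for which the connection preserves the universal flag. The Whitney formula for this flag is the formula which defines Esnault's classes.
\end{proof}

We recall Beilinson's adeles from \cite{Be}, \cite{Hu} and \cite{HY}. A \emph{chain} is a sequence $\xi=(x_0,\ldots,x_q)$ of scheme points, each in the closure of the preceding one. For $\sM$ coherent, one puts $\sM_\emptyset=\sM$ and defines inductively $\sM_{(x_0,\xi')}=\varprojlim_k(\sM_{x_0}/\mathfrak m_{x_0}^k\sM_{x_0})_{\xi'}$. This exact functor extends to quasi-coherent sheaves by direct limits. The adeles $\A^q(\sM)\subset\prod_\xi\sM_\xi$ form a cosimplicial sheaf which resolves $\sM$, and $\A^0(\sM)=\prod_x\hat\sM_x$ for $\sM$ coherent. The compatible families of elements of $\Omega^\bullet(\Delta^q)\otimes\A^q(\Omega_X^\bullet)$, with polynomial forms on the simplices, form an algebra of forms $\sA_X$, filtered by the degree in $\Omega^\bullet_X$. It is contravariant in $X$. Integration over simplices is a filtered quasi-isomorphism to the complex of adeles, so $\sA_X$ is a resolution.

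We need two remarks. First, if $y$ is a closed point in the closure of $x_q$, then
\begin{equation}\label{inj}
\sM_\xi\to\sM_{(\xi,y)}\quad\text{is injective.}
\end{equation}
For $q=0$ this follows from the faithful flatness of $\sO_y\to\hO_y$, and the general case follows by induction. Secondly, an endomorphism as in Claim \ref{cl:endo}(ii) acts on $\bar E\otimes\hO_x$ for every scheme point $x\in D_i$. Its actions at $x$ and at a specialization $y$ agree over $\sO_{(x,y)}$, as this ring is $t_i$-adically separated.

Consider a bundle $\bar E$ of rank $r$ on $X$. A \emph{family} consists, for each scheme point $x$, of a connection $\nabla_x$ on $\bar E\otimes\hO_x$ and of forms $\eta_{x,1},\ldots,\eta_{x,r}\in\Omega_X^1\otimes\hO_x$. It defines an $\sA_X$-connection $\nabla_\bullet$ on $\bar E$ and sections $\eta_j$ of $F^1\sA_X^1$. On the chain $\xi$, with barycentric coordinates $s_a$, they are
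$$\nabla_\bullet=\sum_as_a\nabla_{x_a},\qquad\eta_j=\sum_as_a\eta_{x_a,j}.$$
A \emph{framing} $b$ is a choice of a basis $b_y$ of $\bar E\otimes\hO_y$ for each closed point $y$.

\begin{defn}
A family is \emph{adapted} to $b$ if, for all $x$ and all closed $y$ in the closure of $x$, the matrix of $\nabla_x$ in the basis $b_y$, over $\sO_{(x,y)}$, is upper triangular with diagonal $(\eta_{x,1},\ldots,\eta_{x,r})$.
\end{defn}

\begin{lem}\label{lem:adapt}
For a family adapted to $b$, the class
\begin{equation}\label{class}
c(\bar E,\nabla_\bullet)\cdot\prod_j(1+[\eta_j])^{-1}
\end{equation}
has curvature $0$ in positive degrees, so its components lie in $AD^n_\infty(X)$. It is the same for all families adapted to $b$.
\end{lem}
\begin{proof}
By \eqref{inj}, we may compute the Chern forms on a chain $\xi$ in the basis $b_y$, over $\sO_{(\xi,y)}$. There the matrix of $\nabla_\bullet$ is upper triangular with diagonal $(\eta_j)$. So its curvature is upper triangular with diagonal $(d\eta_j)$, and the total Chern form is $\prod_j(1+d\eta_j)$.

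Given two adapted families, take their linear interpolation with a parameter $s$. It takes values in the resolution $\sA_X[s,ds]$, where $s$ and $ds$ have filtration $0$. It is still triangular, so \eqref{class} gives classes in $AD^n_\infty(X,\sA_X[s,ds])=AD^n_\infty(X)$. The evaluations at $s=0$ and $s=1$ both induce the identity of this group.
\end{proof}

The same holds if $\Omega_X^\bullet$ is replaced throughout by $\Omega'=\Omega^\bullet_X(\log D)$ or $\Omega'=\Omega_X^\bullet(*D)$. The classes then lie in $AD^n_\infty(X,\Omega')$.

Now let $(E,\nabla)$ be of type $\theta$. At each closed point $y$, take a normal basis for which the $\omega_j-\theta_j$ have no pole and the $N_i$ are upper triangular. Multiply its vectors by units so that the diagonal of the connection matrix becomes exactly $\theta$. We call the result a \emph{normal framing}.

For a scheme point $x$, let $P_x\subset P$ be the subspace of forms without a pole at $x$. It depends only on $I(x)$. Choose a linear projector $\sigma_x$ of $P$ with kernel $P_x$, depending only on $I(x)$, and local equations $t_{i,x}\in\sO_x$ of the $D_i$. For $\varphi\in P/P_x$ put $e_{x,\varphi}=\prod_{i\in I(x)}e_{i,\varphi}$. We define
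\begin{equation}\label{family}
\nabla_x=\nabla-\sum_{\varphi\in P/P_x}\sigma_x(\varphi)\,e_{x,\varphi}-\sum_{i\in I(x)}N_i\,d\log t_{i,x},\qquad\eta_{x,j}=\theta_j-\sigma_x(\theta_j).
\end{equation}

\begin{claim}\label{cl:family}
The first sum in \eqref{family} is finite, $\nabla_x$ has no pole on $\bar E\otimes\hO_x$, and the family \eqref{family} is adapted to every normal framing.
\end{claim}
\begin{proof}
Let $y$ be a closed point in the closure of $x$. In a normal basis at $y$, the endomorphism $e_{x,\varphi}$ projects to the vectors with $\theta_j\equiv\varphi$ modulo $P_x$. So the matrix of $\nabla_x$ is
$$\diag\big(\omega_j-\sigma_x(\theta_j)\big)+\sum_{i\in I(x)}N_i\,d\log(t_i/t_{i,x})+\sum_{i\in I(y)\setminus I(x)}N_i\,d\log t_i.$$
It has no pole over $\sO_{(x,y)}$. By \eqref{inj}, applied to the sheaf of polar parts, $\nabla_x$ has no pole. The matrix is upper triangular, and passing to the normal framing replaces $\omega_j$ by $\theta_j$ on the diagonal.
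\end{proof}

We define $c(E,\nabla,\theta)=1+\sum_nc_n(E,\nabla,\theta)$ to be the class \eqref{class} of the family \eqref{family}. By Lemma \ref{lem:adapt} it does not depend on the $\sigma_x$ and the $t_{i,x}$.

\begin{thm}\label{thm:type}
For $(E,\nabla)$ of type $\theta$, the classes $c_n(E,\nabla,\theta)\in AD^n_\infty(X)$ lift $c_n(\bar E)\in CH^n(X)$ and have the following properties.
\begin{itemize}
\item[(i)] They commute with all morphisms of pairs.
\item[(ii)] In the situation of Claim \ref{cl:sub}, $c(E,\nabla,(\theta',\theta''))=c(E',\nabla,\theta')\,c(E'',\nabla,\theta'')$.
\item[(iii)] Let $\Omega'=\Omega_X^\bullet(*D)$, or $\Omega'=\Omega_X^\bullet(\log D)$ if the $\theta_j$ are logarithmic. The image of $c(E,\nabla,\theta)$ in $AD(X,\Omega')$ is $c(\bar E,\nabla)-[\sum_j\theta_j]$. So $c_n(E,\nabla,\theta)$ lifts $c_n(\bar E,\nabla)$ for $n\ge2$, and for all $n$ if $\theta=0$.
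\end{itemize}
\end{thm}
\begin{proof}
The $[\eta_j]$ have Chow class $0$, which gives the first assertion.

(i) Let $b$ be a normal framing. The pull back by $f$ of the family \eqref{family} is adapted to $f^*b$. By the proof of Claim \ref{cl:pull}, $f^*b$ differs from a normal framing by upper triangular matrices with constant diagonal. Such a change preserves adaptedness, so Lemma \ref{lem:adapt} applies.

(ii) Use the same $\sigma_x$ and $t_{i,x}$ for the three connections. By Claim \ref{cl:endo}(ii), the exact sequence $0\to\bar E'\to\bar E\to\bar E''\to0$ is compatible with the $\nabla_\bullet$. Apply Proposition \ref{prop:cw}.

(iii) The constant family $\nabla_x=\nabla$, $\eta_{x,j}=\theta_j$ has values in $\Omega'$ and is adapted to a normal framing. So the image is $c(\bar E,\nabla)\prod_j(1+[\theta_j])^{-1}$. Now use \eqref{prod}.
\end{proof}

The polar parts do not determine $\theta$, even up to regular forms, since they may be matched in different ways at different points of $D$. This does not affect the classes.

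\begin{prop}\label{prop:indep}
Let $X$ be projective, and let $(E,\nabla)$ be of types $\theta$ and $\theta'$. Then $c_n(E,\nabla,\theta)=c_n(E,\nabla,\theta')$ for $n\ge2$. For $n=1$ the difference is the class of a closed regular $1$-form.
\end{prop}
\begin{proof}
The case $n=1$ holds because both classes lift $c_1(\bar E)$. Let $n\ge2$ and $H=H^0(X,\Omega^1_X)$. By \cite{D2},
$$H^1(U_{\rm an},\C)=H\oplus\overline{H^0(X,\Omega^1_X(\log D))}.$$
So $P=H\oplus P^0$, where $P^0$ consists of the forms whose class lies in the second summand. As $H\subset P_x$, we can choose the $\sigma_x$ to preserve $P^0$. Adding $h\in H$ to $\theta_j$ adds $[h]$ to $[\eta_j]$, and by \eqref{prod} this changes only $c_1$. So we may assume that all $\theta_j,\theta'_j$ lie in $P^0$.

The connection $\nabla_\bullet$ is the same for $\theta$ and $\theta'$. By \eqref{prod}, $c_n(E,\nabla,\theta)$ is $c_n(\bar E,\nabla_\bullet)$ minus the $n$-th elementary symmetric function of the $[\eta_j]$. So the difference of the two classes is $[\beta]$, where
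$$\beta=\sum_{j_1<\ldots<j_n}\big(\eta'_{j_1}\,d\eta'_{j_2}\cdots d\eta'_{j_n}-\eta_{j_1}\,d\eta_{j_2}\cdots d\eta_{j_n}\big).$$
We show that the closed form $\beta$ has class $0$ in $\H^{2n-1}(X,\Omega_X^{\ge n})$.

Let $\sR$ be the subsheaf of the constant sheaf $P^0$ with stalks $P^0\cap P_x$. We first show that the class of $\beta$ comes from $H^{n-1}(X,\bigwedge^n_\C\sR)$ by the wedge product. For each $I$ with $\bigcap_{i\in I}D_i\neq\emptyset$, let $j_I$ be the inclusion of $U_I=X\setminus\bigcup_{i\notin I}D_i$. These open sets cover $X$, and $U_I\cap U_J=U_{I\cap J}$. So every sheaf $\sM$ has the \v Cech resolution
$$\sC^q(\sM)=\prod_{I_0\subset\ldots\subset I_q}(j_{I_0})_*j_{I_0}^*\sM.$$
Putting $I_a=I(x_a)$ defines a map of resolutions $\sC^\bullet(\Omega_X^\bullet)\to\A^\bullet(\Omega_X^\bullet)$. Indeed, the conditions $I(x_a)=I_a$ are given by idempotents coming from $\A^0(\sO_X)$, and on the corresponding factor the equations of the $D_i$, $i\notin I_0$, are units.

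Now $\eta_{x,j}$ depends only on $I(x)$ and lies in $\sR(U_{I(x)})$. So for each $I_0\subset\ldots\subset I_q$, the formula for $\beta$ defines an element of $\Omega^{n-1}(\Delta^q)\otimes\bigwedge^n\sR(U_{I_0})$. This element is closed on $\Delta^q$. To see this, choose $x$ with $I(x)=I_q$. Then $d\eta_j=-\sum_ads_a\,\sigma_{I_a}(\theta_j)$ depends only on $\theta_j$ modulo $P_x$. And $\theta$ and $\theta'$ agree modulo $P_x$ up to order, since in both the multiplicity of $\varphi$ is the rank of $e_{x,\varphi}$. By Stokes' formula, integration over $\Delta^{n-1}$ gives a global cocycle in $\sC^{n-1}(\bigwedge^n\sR)$. It maps to the integral of $\beta$, as wanted.

For $\varphi\in P^0$ write $\varphi=\bar\lambda+dg$ on $U_{\rm an}$, where $\lambda$ is a logarithmic form and $g$ is a $\sC^\infty$ function vanishing at a base point. Both $\bar\lambda$ and $g$ are linear in $\varphi$. If $\varphi$ has no pole on $U_I$, its periods around the $D_i$, $i\in I$, vanish. Then $\lambda$ has no pole on $U_I$, and $g$ extends to a $\sC^\infty$ function there. Thus $\varphi\mapsto\varphi$ and $\varphi\mapsto\bar\lambda$ are homotopic maps from $\sR[-1]$ to the $\sC^\infty$ de Rham complex of $X_{\rm an}$. Their $n$-fold products are homotopic as well. The first has values in forms of type $(n,0)$, the second in forms of type $(0,n)$. Hence the image of $H^{n-1}(X,\bigwedge^n\sR)$ in $H^{2n-1}(X_{\rm an},\C)$ lies in $F^n\cap\bar F^n=0$. As $\H^{2n-1}(X,\Omega_X^{\ge n})$ injects into $H^{2n-1}(X_{\rm an},\C)$, we are done.
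\end{proof}

\section{Spectral forms}

We now prove Theorem \ref{thm3}. In order to have a harmonic metric, we need the vanishing of two Chern numbers. The analogous statement for Deligne--Malgrange filtered bundles is in \cite{M1}.

\begin{claim}\label{cl:chern}
Let $(E,\nabla)$ be elementary on a projective pair of dimension $d$, and let $L$ be ample. Then $c_1(\bar E)\cdot L^{d-1}=0$ and $\ch_2(\bar E)\cdot L^{d-2}=0$.
\end{claim}
\begin{proof}
By Claim \ref{cl:pull} we may cut $X$ down to a curve or a surface. On a curve, the residue theorem for $\det\bar E$ shows that $\deg\bar E\in\Z\cap V=0$.

Let $X$ be a surface, and put $R_i=S_i+N_i$. For a scheme point $x\in D$ put
$$\Theta_x=\nabla(\Phi_x)+\sum_{l\in I(x)}R_l\,d\log t_{l,x}.$$
For $x=z_i$ we take $\Phi_x$ and $t_{i,x}$ from Claim \ref{cl:endo}(iii). For $x$ closed we take $\Phi_x=\diag(f_j)$ in a normal basis, with the same $f_j$ throughout each block. Put $\Theta_x=0$ for $x\in U$. The connections $\nabla-\Theta_x$ have no poles, so their differences form an adelic cocycle for the Atiyah class of $\bar E$. The trace on $H^2(X,\Omega_X^2)$ is the sum of Parshin's residues (\cite{Pa}, \cite{Be}). Hence
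$$\pm2\ch_2(\bar E)=\sum_i\sum_{x\in D_i\text{ closed}}\Res_{D_i,x}\tr(\Theta_{z_i}\wedge\Theta_x).$$
All summands of the $\Theta$ are $\nabla$-closed. So the terms containing some $\nabla(\Phi)$ are exact and have residue $0$. Let $p_{i,\alpha}$ be the projector to the $\alpha$-eigenspace of $S_i$. The right hand side becomes $\sum_{i,\alpha}\alpha\,\delta_{i,\alpha}$, where
$$\delta_{i,\alpha}=\sum_{x}\sum_{l\in I(x)}\tr(p_{i,\alpha}R_l)\,\Res_{D_i,x}(d\log t_{i,z_i}\wedge d\log t_{l,x}).$$
These residues are integers, almost all $0$, and the traces lie in $V$. So $\delta_{i,\alpha}\in V$.

On the other hand, for $x\in D_i$ the connections $\nabla-\Theta_x$ commute with $p_{i,\alpha}$. They restrict to an adelic connection on the bundle $p_{i,\alpha}\bar E|_{D_i}$. Up to sign, the degree of this bundle is therefore the sum over $x$ of the residues of $\tr(p_{i,\alpha}(\Theta_x-\Theta_{z_i}))|_{D_i}$, that is
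$$\sum_x\Res_{D_i,x}\big(d\log t_{i,z_i}\wedge\tr(p_{i,\alpha}(\Theta_x-\Theta_{z_i}))\big).$$
Dropping exact terms again, this is $\delta_{i,\alpha}$. So $\delta_{i,\alpha}\in\Z\cap V=0$.
\end{proof}

We call an elementary connection \emph{good} if at each point the $f_j$ form a good set of irregular values in the sense of \cite{M1}. Then the $f_j$ can be taken convergent, and each $f_j-f_l$ either has no pole or is a unit divided by a nonconstant monomial in the $t_i$. Goodness is preserved by pull back and by passing to subquotients. We use the following results, for a projective pair $(X,D)$.

\smallskip
(A) \emph{Resolution of turning points} (\cite{Ke}, \cite[Chapter~16]{M1}). Let $(E,\nabla)$ be a flat connection on $U$. After a projective modification of the pair which is an isomorphism over $U$, there is an $m$ with the following property. At each closed point, after completing and adjoining $m$-th roots of the $t_i$, the connection is a direct sum of regular singular connections twisted by $d+df$, where the $f$ form a good set.

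\smallskip
(B) \emph{The Kobayashi--Hitchin correspondence} (\cite[Theorem~16.1.1]{M1}, \cite[Theorem~1.1]{M2}). A stable good filtered flat bundle with $c_1\cdot L^{d-1}=\ch_2\cdot L^{d-2}=0$ comes from a good wild harmonic bundle. We apply this to $\bar E$ with the trivial parabolic structure, where $(E,\nabla)$ is good, elementary and irreducible. Stability is then automatic, and the numerical conditions are Claim \ref{cl:chern}. In a local frame of $\bar E$, the harmonic metric and its inverse are $O(\prod|t_i|^{-\epsilon})$ for all $\epsilon>0$. The Higgs field $\vartheta$ has the irregular values $f_j/2$ (\cite[Sections~1.2 and~7.4]{M1}). Thus near $x\in D$, each eigenvalue of $2\vartheta$ is the sum of some $df_j$ and of a form with bounded coefficients in a frame of $\Omega_X^1(\log D)$.

\smallskip
(C) \emph{Polar parts on a curve} (\cite{Si} in the tame case; \cite[Theorem~0.1]{BB}, \cite[Chapters~7, 8 and~11]{M1}). Suppose that an elementary connection on a curve has a wild harmonic metric with the growth in (B). Then at each puncture, with coordinate $z$, the eigenvalues of $2\vartheta$ are $\omega_1,\ldots,\omega_r$, with multiplicities, up to $o(1)\,dz/z$. This is the case of parabolic weight $0$ in the dictionary between connections and Higgs fields. In rank $1$, the metric $1$ on $(\sO,d+\omega)$ has $\vartheta=\omega/2$.

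\begin{proof}[Proof of Theorem \ref{thm3}]
By Chow's lemma and resolution of singularities, we may assume that $\bar X=X$ is part of a projective pair, and then that the conclusion of (A) holds. There are finitely many exponents modulo $\frac1m\Z$, as they can be read off at the generic points of $D$. Adjoin $m'$-th roots of local equations of the $D_i$ on a finite open cover, and resolve. For $m'$ sufficiently divisible, the formal decompositions become unramified with exponents in $\Z+V$. Multiplying basis vectors by monomials, we obtain normal bases. So we may assume that $(E,\nabla)$ is good and elementary. By Claims \ref{cl:pull} and \ref{cl:sub} it suffices to treat its composition factors, so we may assume that it is irreducible.

Let $\vartheta$ be as in (B). The coefficients of its characteristic polynomial are meromorphic along $D$, hence algebraic. As $\vartheta\wedge\vartheta=0$, this polynomial is a product of linear factors at each point of $U$. This is a closed condition, so it also holds over a finite extension of $\C(X)$. We obtain a projective pair $(Y,B)$ and a generically finite surjection $\pi:Y\to X$ with $B=\pi^{-1}(D)$, on which the eigenvalues of $2\vartheta$ are rational $1$-forms $\theta_1,\ldots,\theta_r$. They have no poles on $Y\setminus B$, as their coefficients are integral over $\sO_U$.

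Let $y\in B$ be a closed point, and let $f_l,\omega_l$ be the data \eqref{nf} at $\pi(y)$. By (B), for each $j$ there is a $k$ such that $\theta_j-\pi^*df_k$ is logarithmic at $y$. So $d\theta_j$ is a global logarithmic $2$-form which is exact on $Y\setminus B$. Global logarithmic forms inject into the cohomology of $Y\setminus B$ \cite[3.2.13, 3.2.14]{D2}. Hence $d\theta_j=0$.

It remains to match the polar parts at $y$. Let $v_a$ be the local equations of the components of $B$ through $y$. Up to forms without poles,
\begin{equation}\label{diff}
\theta_j-\pi^*\omega_l=\pi^*d(f_k-f_l)+\sum_a\rho_a\,d\log v_a,\qquad\rho_a\in\C.
\end{equation}
Choose positive integers $m_a$ with $\sum_a m_a\rho_a\ne0$ for each of the finitely many nonzero vectors $\rho$ which occur. Choose a smooth projective curve $\gamma:C\to Y$ and a point $c$ above $y$ at which $\gamma^*v_a$ vanishes to order $m_a$.

If \eqref{diff} has a pole at $y$, then its pull back has a pole at $c$. Indeed, if $f_k-f_l$ has a pole, goodness gives a pole of order at least $2$. Otherwise there is a nonzero residue.

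The harmonic metric pulls back to a wild harmonic metric on $C$, with the growth in (B). By (C), after renumbering, no $\gamma^*(\theta_j-\pi^*\omega_j)$ has a pole at $c$. Thus no $\theta_j-\pi^*\omega_j$ has a pole at $y$, and $\pi^*(E,\nabla)$ is of type $\theta$.
\end{proof}

\section{Traces}

\begin{claim}\label{cl:trace}
A proper, generically finite surjection $\pi:Y\to X$ of smooth varieties induces maps
$$\pi_*:AD^n_\infty(Y)\to AD^n_\infty(X),\qquad\pi_*:\H^i_{\pi^{-1}Z}(Y,\Omega_Y^{\ge n})\to\H^i_Z(X,\Omega_X^{\ge n}),$$
for $Z\subset X$ closed. They are transitive, commute with restriction to open subsets of $X$, and satisfy $\pi_*\pi^*=\deg\pi$. The first lifts the push forward of Chow groups.
\end{claim}
\begin{proof}
We replace each term of $\sK_n\to\Omega^n\to\Omega^{n+1}\to\ldots$ by its Cousin resolution, whose term of degree $q$ is the sum of the $H^q_y$ over the points $y$ of codimension $q$. For $\sK_n$ this is the Gersten complex, on which the norm maps define a push forward \cite{Ro}. For the $\Omega^p$, Grothendieck's trace defines a push forward which commutes with $d$ (\cite[II.2]{Ha}, \cite{EZ}). Both are transitive and local on $X$. Both kill the summand of $y$ unless $\C(y)$ is finite over $\C(\pi(y))$.

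On the summand of $y$, the map induced by $d\log$ is, up to a universal sign, the composition
$$K^M_{n-q}(\C(y))\xrightarrow{d\log}\Omega^{n-q}_{\C(y)}\to H^q_y(\Omega^n_Y),$$
where the second arrow is the trace for the embedding of the closure of $y$. So $d\log$ commutes with the push forward, by the transitivity of traces and the identity ${\rm Tr}\circ d\log=d\log\circ{\rm Norm}$ for finite field extensions. We thus get a map of complexes of flasque sheaves, which defines $\pi_*$. Its composition with $\pi^*$ is $\deg\pi$ times the augmentation, as one checks at the generic point.
\end{proof}

Let $X\supset U$ and $(E,\nabla)$ be as in Theorem \ref{thm1}. Choose a proper compactification $\bar X\supset X$, and $\pi:Y\to\bar X$ and $\theta$ as in Theorem \ref{thm3}. Put $Y_X=\pi^{-1}(X)$. Let $\ch_n(\pi^*E,\nabla,\theta)$ be the components of the Chern character, formed from the $c_i(\pi^*E,\nabla,\theta)$ by Newton's formulae.

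\begin{defn}
For $n\ge1$ we put
$$\ch_n(E,\nabla)_X=\frac1{\deg\pi}\,\pi_*\big(\ch_n(\pi^*E,\nabla,\theta)|_{Y_X}\big)\in AD^n_\infty(X)\otimes\Q.$$
The classes $c_n(E,\nabla)_X$ are formed from these by the inverse formulae.
\end{defn}

The following contains Theorem \ref{thm1}.

\begin{thm}\label{thm:main}
For $n\ge2$, the classes $c_n(E,\nabla)_X$ and $\ch_n(E,\nabla)_X$ do not depend on $\bar X$, $Y$ and $\theta$. For $n=1$ they are well defined up to the class of a closed regular $1$-form. For $n\ge2$ one has:
\begin{itemize}
\item[(i)] The class $c_n(E,\nabla)_X$ commutes with restriction to open subsets of $X$, and restricts on $U$ to $c_n(E,\nabla)$.
\item[(ii)] For an exact sequence $0\to E'\to E\to E''\to0$ of flat connections,
$$c_n(E,\nabla)_X=\sum_{a+b=n}c_a(E',\nabla)_X\cdot c_b(E'',\nabla)_X.$$
\item[(iii)] If $g:X'\to X$ is a proper, generically finite surjection with $X'$ smooth, then $g_*\ch_n(g^*E,\nabla)_{X'}=\deg g\cdot\ch_n(E,\nabla)_X$.
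\item[(iv)] Suppose that $(X,X\setminus U)$ is a pair on which $(E,\nabla)$ is of type $\theta^0$, and that $X$ is projective or $\theta^0=0$. Then $c_n(E,\nabla)_X=c_n(E,\nabla,\theta^0)$.
\end{itemize}
\end{thm}
\begin{proof}
The classes of closed regular $1$-forms make up the kernel of $AD^1_\infty\to CH^1$. By \eqref{prod} they annihilate $AD^m_\infty$ for $m\ge1$. So in Newton's formulae of degree $n\ge2$, only the Chow class of $c_1=\ch_1$ matters.

Any two choices of $Y$ are dominated by a third projective pair, generically finite over both. By Theorem \ref{thm:type}(i) and Claim \ref{cl:trace}, pulling back to it does not change $\ch_n(E,\nabla)_X$. We are left with two types on the same projective pair, and Proposition \ref{prop:indep} applies. This proves the independence. Assertion (iii) follows by choosing a $Y$ which serves for both $X$ and $X'$.

The first part of (i) is clear. By Theorem \ref{thm:type}(iii), the restriction of $c(\pi^*E,\nabla,\theta)$ to $\pi^{-1}(U)$ is $\pi^*c(E,\nabla)-[\sum_j\theta_j]$. So $\ch_n(E,\nabla)_X$ restricts to $\ch_n(E,\nabla)$ for $n\ge2$, and for $n=1$ up to a closed form. This gives the second part.

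For (ii), choose $Y$ so that $\pi^*E$ is elementary and $\pi^*E'$, $\pi^*E''$ are of types $\theta'$, $\theta''$. Use the type $(\theta',\theta'')$ for $\pi^*E$. By Theorem \ref{thm:type}(ii), the Chern character is additive on $Y$. So it is additive on $X$, and this is equivalent to the Whitney formula.

For $X$ projective, (iv) is the case $Y=X$. If $\theta^0=0$, then $\pi^*E$ is of types $0$ and $\theta$ on $Y_X$. So the $\theta_j$ have no poles on $Y_X$, and there $\eta_j=\theta_j$. Thus $c(\pi^*E,\nabla,\theta)|_{Y_X}=\pi^*c(E,\nabla,0)-[\sum_j\theta_j]$, and we conclude as in (i).
\end{proof}

The corollary in the introduction follows, since the Chow class of an element of $AD^n_\infty(X)$ dies in de Rham cohomology.

\begin{proof}[Proof of Theorem \ref{thm2}]
Consider the exact sequence
$$AD^n_\infty(X)\to AD^n_\infty(X,\Omega_X^\bullet(*D))\to\H^{2n}_D(X,\Omega_X^{\ge n}).$$
The class $c_n(\bar E,\nabla)$ in the middle group restricts to $c_n(E,\nabla)$ on $U$. Let $o$ be its image on the right. With $\pi:Y_X\to X$ as above, Theorem \ref{thm:type}(iii) gives $\pi^*o=0$ for $n\ge2$. So $\deg\pi\cdot o=0$ by Claim \ref{cl:trace}. As $o$ lies in a complex vector space, $o=0$.

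For the last assertion, choose a basis $\exp(2\pi\sqrt{-1}\,\alpha_k)$ of the group generated by the eigenvalues. Then $1$ and the $\alpha_k$ are linearly independent over $\Q$. So we may choose $V$ to contain the $\alpha_k$, and the connection is elementary.
\end{proof}

\begin{ex}\label{ex}
One has $AD^1(\P^1)=0$, while $(\sO,d+dx)$ has a class of infinite order in $AD^1(\A^1)=\C[x]dx$. So Theorem \ref{thm1} fails for $n=1$.

Let $n,m\ge2$. Let $X$ be the total space of $\sO(-m)$ on $\P^{n-1}$, and let $U=(\A^n\setminus0)/\mu_m$ be the complement of the zero section. It has the homotopy type of the lens space $S^{2n-1}/\mu_m$. Let $M$ be the flat line bundle given by a generator $\chi$ of $H^1(U_{\rm an},\Z/m)$, and let $E=M^{\oplus n}$. The regulator of $c_n(E,\nabla)=c_1(M,\nabla)^n$ is, up to sign, the image of $\chi\cup(\delta\chi)^{n-1}$, where $\delta$ is the Bockstein map. This class generates $H^{2n-1}(U_{\rm an},\Z/m)$, so the regulator has order $m$ in $H^{2n-1}(U_{\rm an},\C/\Z(n))$. But $H^{2n-1}(X_{\rm an},\C/\Z(n))=0$. Hence $a\cdot c_n(E,\nabla)$ lifts to $AD^n(X)$ only if $m$ divides $a$.
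\end{ex}

\end{document}
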